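# The stable birational type of a very general hypersurface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a very general complex hypersurface of degree $d\ge 9$ and any dimension $n\ge3$. We prove that the primitive Hodge structure of $X$ occurs in every smooth projective variety stably birational to $X$. If $d\nmid n+2$, or if $d$ is large, it follows that every smooth hypersurface of degree $d$ stably birational to $X$ is isomorphic to $X$. The main step is to show that $X$ has no cohomological decomposition of the diagonal. We also prove Chen and Stapleton's congruence for degrees of rational endomorphisms, and Kollár's non-ruledness theorem, with degree bounds independent of the dimension.

## 1. Introduction

Throughout, $X\subset\mathbb P^{n+1}_{\mathbb C}$ is a very general hypersurface of degree $d$ and dimension $n\ge 3$. The interesting range is the Fano range $d\le n+1$.

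### Known results

Chen and Stapleton [CS] proved that every rational endomorphism of $X$ has degree $0$ or $1$ modulo a prime $p$ when $d\ge p\lceil (n+3)/(p+1)\rceil$. They use the differential forms in characteristic $p$ with which Kollár [K95] proved non-ruledness. The best bounds for non-ruledness and for the absence of conic bundle structures are $d\ge2\lceil (n+2)/3\rceil$ and $d\ge 3\lceil (n+2)/4\rceil$, due to Fiammengo [Fi]. All these bounds grow linearly with $n$.

A basic question is whether the birational type of $X$ determines $X$. Birational rigidity gives a positive answer for $d=n+1$ (see [K19]), and for $d=n$ large [Pu].

For stable birational equivalence, Hotchkiss [Ho] and Böhning–von Bothmer–Pirutka–Zhang [BBPZ] recently proved that $X$ is stably irrational for all $d\ge4$. By Shinder [Sh], two independently chosen very general hypersurfaces are then not stably birational.

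Voisin [V26] proved the much stronger statement that a very general cubic or quartic *threefold* is determined by its stable birational type. Her results in higher dimension are conditional. They require that $X$ have no *cohomological* decomposition of the diagonal. As she explains, the methods behind the recent irrationality results exclude only a Chow-theoretic decomposition, and an example of Ottem shows that the two notions differ.

### New results

**Theorem A.** *Let $d\ge9$, and let $X'$ be a smooth projective variety satisfying one of the following:*

* *$X'$ is stably birational to $X$;*
* *there is a generically finite dominant rational map $X'\dashrightarrow X$ whose degree is prime to some prime $p\le (d-1)/4$, for example a map of odd degree.*

*Then:*

1. *$H^n(X,\mathbb Q)_{\rm prim}$ is isomorphic to a Hodge substructure of $H^n(X',\mathbb Q)$.*
2. *Suppose that $d\nmid n+2$ or $d\ge d_0$. If $X'$ is a smooth hypersurface of degree at most $d$, of any dimension, then $X'\cong X$.*

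Here $d_0$ is the absolute constant in Voisin's generic Torelli theorem [V22]. The extra hypothesis in (2) is used only to apply the generic Torelli theorems of Donagi and Voisin.

Call an $n$-cycle on $X\times X$ *negligible* if it is supported on $X\times D$ for a proper closed subset $D\subset X$. Theorem A follows from the next result.

**Theorem B.** *Let $p$ be a prime and $d\ge4p+1$. If a negligible cycle $\Theta$ acts on $H^n(X,\mathbb Q)_{\rm prim}$ as multiplication by an integer $\lambda$, then $p\mid\lambda$. In particular, for $d\ge9$, $X$ has no cohomological decomposition of the diagonal.*

The same degeneration removes the dependence on $n$ from the theorems of Kollár and Chen–Stapleton.

**Theorem C.**

1. *If $d\ge5$ and $n\ge8$, then $X$ is not ruled.*
2. *Let $p$ be an odd prime and $d\ge3p+1$. Every rational endomorphism of $X$ has degree $\equiv0$ or $1\pmod p$. Every generically finite dominant map $V\times\mathbb P^1\dashrightarrow X$ has degree divisible by $p$.*

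Thus, in every dimension, $X$ is not birational to a conic bundle if $d\ge10$, nor to an elliptic fibration with a section if $d\ge16$. For $n\gg d$, $X$ is unirational, so endomorphisms of degree $>1$ do exist. We do not address the conjecture of [CS] that some Fano hypersurfaces have none.

### Method

We use Mori's degeneration [Mo] with a number of auxiliary equations proportional to $n$, rather than one. It produces a fibration $W\to Z$ over a complete intersection $Z$ whose canonical bundle is much more positive than that of $X$. A related sum-of-squares degeneration was used over non-closed fields in [K04].

In characteristic $p$, special members $W_0$ carry a form $\eta$ of the kind used by Kollár and Totaro [K95, To]. The main new step is that a correspondence acting by $\lambda$ on the vanishing cohomology of the generic $W$ also acts by $\lambda$ on $\eta$. We prove this over the whole parameter space, using the flatness of its absolute integral closure. A negligible correspondence kills $\eta$, and Theorem B follows. The deduction of Theorem A parallels [V26].

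We put $N=n+1$. We take the coefficients of $X$ to be algebraically independent over $\mathbb Q$.

## 2. Traces of differential forms

Let $V\to S$ be smooth of relative dimension $n$, and let $g:T\to V$ be proper. Assume that $T$ is integral and that the generic fibre of $T\to S$ is geometrically integral of dimension $n$. We need two cases:

* (i) $S$ is a smooth variety over a perfect field;
* (ii) $S$ is the spectrum of a discrete valuation ring, $T$ is normal, and $T\to S$ is smooth at the generic points of the closed fibre.

The complex $g^!\Omega^n_{V/S}$ lies in degrees $\ge0$. Its cohomology in degree $0$ is a torsion-free $S_2$ sheaf $\omega_{T/S}$, equal to $\Omega^n_{T/S}$ where $T\to S$ is smooth. This identification extends to a map $\Omega^n_{T/S}\to\omega_{T/S}$. In case (i) the extension is the fundamental class of $T$ [Li], twisted by $K_S^{-1}$. In case (ii) it exists by the $S_2$ property.

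Wedging with $g^*\Omega^{n-j}_{V/S}$ and applying Grothendieck duality gives
$$\operatorname{tr}:Rg_*\bigl(\Omega^j_{T/S}/\text{torsion}\bigr)\to\Omega^j_{V/S}.\tag{2.1}$$

In case (ii), $T$ is flat over $S$, so duality commutes with restriction to the geometric closed fibre. The trace of Kähler forms restricts to the sum of the traces for the components of that fibre. Indeed, the two maps to its dualizing sheaf agree on the dense smooth locus, hence everywhere.

For a smooth projective $n$-fold $V$ over an algebraically closed field, a *correspondence* will mean an integer combination of projective $n$-folds $T$ equipped with maps $f,g:T\to V$. Each $T$ acts on $H^i(V,\Omega^j_V)$ by $\operatorname{tr}\circ f^*$. Over $\mathbb C$ this is the usual action of the cycle $(f,g)_*[T]$. A correspondence is *negligible* if none of the maps $g$ is dominant.

## 3. A divisibility criterion

Let $k=\overline{\mathbb F}_p$ and let $\Lambda$ be its ring of Witt vectors. Let $Y$ be smooth and projective over $\Lambda$, with connected fibres of dimension $n+1$, and let $L$ be ample. Let $B$ be a finite free $\Lambda$-module, viewed as an affine space, with a linear map to $H^0(Y,L)$. For $F\in B$ put $W_F=\{F=0\}$, and let $\operatorname{Sing}W_F$ be the scheme $\{F=dF=0\}$. Fix $i,j\ge1$ with $i+j=n$.

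Write the bundle of $1$-jets of $L$ as $\mathcal J\otimes L$, so that there is an extension
$$0\to\Omega^1_Y\to\mathcal J\to\mathcal O_Y\to0.$$
The jet $\sigma_F$ of $F$ is a section of $\mathcal J\otimes L$ with zero scheme $\operatorname{Sing}W_F$. Away from this scheme, $\Omega^1_Y(\log W_F)$ is the cokernel of $\sigma_F:L^{-1}\to\mathcal J$.

Consider the following Koszul complexes, in degrees $0\le l\le i$:
$$\mathcal K^l=\textstyle\bigwedge^{j+2+l}\mathcal J\otimes L^{l+1},\qquad \overline{\mathcal K}^l=(\Omega_Y^{j+1+l}\otimes L^{l+1})|_{W_F}.$$
Their differentials are $\sigma_F\wedge$ and $dF\wedge$. Contraction with $\mathcal J\to\mathcal O_Y$ gives, with suitable signs, a map of complexes $\mathcal K\to\overline{\mathcal K}$.

Away from $\operatorname{Sing}W_F$, the complex $\mathcal K$ resolves $\Omega^{j+1}_Y(\log W_F)$, and $\overline{\mathcal K}$ resolves $\Omega^j_{W_F}$ through $\beta\mapsto dF\wedge\beta$. The map between them is the residue. For smooth $W_F$ we obtain a map
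$$H^0(Y,K_Y\otimes L^{i+1})=H^0(Y,\mathcal K^i)\to H^i(W_F,\Omega^j),$$
whose image we call the *residue classes*. They lift to $H^i(Y,\Omega^{j+1}_Y(\log W_F))$, so the Gysin map to $Y$ kills them.

We make three hypotheses, all on the fibre over $k$.

**(H1)** $H^b(Y,\Omega^a_Y\otimes L^{-c})=0$ for $a+b\le n$ and $c>0$. Also $H^0(Y,\Omega^j_Y)=0$.

**(H2)** $B$ generates the $1$-jets of $L$ at every point. Thus $\Sigma=\{(y,F):y\in\operatorname{Sing}W_F\}$ is irreducible of dimension $\dim B-1$. For general $(y,F)\in\Sigma$, the scheme $\operatorname{Sing}W_F$ is finite and imposes independent conditions on $H^0(Y,K_Y\otimes L^{j+1})$.

**(H3)** There is $F_0\in B(k)$, with zero scheme $W_0$, such that:

* every Zariski tangent space of $\operatorname{Sing}W_0$ has dimension at most $j-i-2$;
* there is $\omega\in H^0(Y,\mathcal K^0)$ with $\sigma_{F_0}\wedge\omega=0$, whose image in $\overline{\mathcal K}^0$ is nonzero at some smooth point of $W_0$.

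The section $\omega$ defines a nonzero $j$-form $\eta$ on the smooth locus $W_0^\circ$.

**Theorem 3.1.** *Assume (H1)–(H3). Let $W$ be the geometric generic member of $B$ in characteristic $0$. Let $\Theta$ be a negligible correspondence on $W$ and $\lambda$ an integer. If $\Theta_*-\lambda$ maps all residue classes into the image of $H^i(Y,\Omega^j_Y)$, then $p\mid\lambda$.*

In the rest of this section, $Y$ and $B$ denote the fibres over $k$ unless another base is indicated. By properness of $Y$, we may replace $B$ by an affine neighbourhood $\operatorname{Spec}A$ of $F_0$ on which the tangent space bound in (H3) holds for every member. Put $K=\operatorname{Frac}A$.

Let $\mathcal W\subset Y\times B$ be the universal divisor. Put $\mathcal Y^\circ=(Y\times B)\setminus\Sigma$ and $\mathcal W^\circ=\mathcal W\setminus\Sigma$. On $\mathcal Y^\circ$ there is an exact sequence of $B$-flat sheaves of relative forms
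$$0\to\mathcal G\to\Omega^j_Y\to\Omega^j_{\mathcal W^\circ/B}\to0,\qquad \mathcal G=\Omega^j_Y(\log\mathcal W)(-\mathcal W).\tag{3.1}$$
Set $M=R\Gamma(\mathcal Y^\circ,\mathcal G)[1]$. A Čech complex represents $M$ as a bounded complex of flat $A$-modules, compatibly with base change.

**Lemma 3.2.** *(a) For every smooth member, $H^l(Y,\mathcal G)=0$ for $l\le i$.*

*(b) $H^l(M)=0$ for $l<i$, and $H^i(M)$ is a torsion-free $A$-module.*

*Proof.* Let $\mathfrak p\in B$ have codimension $c$ and residue field $\kappa$. Put $s=\dim\Sigma_\kappa$, with $s=-1$ if $\Sigma_\kappa$ is empty, and put $Y^\circ=Y_\kappa\setminus\Sigma_\kappa$. On $Y^\circ$ we have the Koszul resolution
$$0\to L^{-j-1}\to\mathcal J\otimes L^{-j}\to\dots\to\textstyle\bigwedge^j\mathcal J\otimes L^{-1}\to\mathcal G\to0.$$
Hence $H^l(M\otimes\kappa)$ is filtered by subquotients of
$$H^b\bigl(Y^\circ,\textstyle\bigwedge^a\mathcal J\otimes L^{a-j-1}\bigr),\qquad a+b=l+j+1,\quad 0\le a\le j.$$
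For $b<n-s$, depth allows us to replace $Y^\circ$ by $Y_\kappa$. The resulting groups vanish for $a+b\le n$ by (H1). Therefore
$$H^l(M\otimes\kappa)=0\quad\text{for }l<i-1-s.\tag{3.2}$$
Taking $s=-1$ proves (a).

We claim that, if $c\ge1$, then
$$H^l(M\otimes\kappa)=0\quad\text{for }l<i+1-c.\tag{3.3}$$
This follows from (3.2) when $c\ge s+2$. Since $\Sigma$ is irreducible of dimension $\dim B-1$, the only other possibility is that $\mathfrak p$ is the image of the generic point of $\Sigma$. Then $s=0$ and $c=1$ by (H2), and we must treat $l=i-1$.

Only $(a,b)=(0,n)$ contributes. So $H^{i-1}(M\otimes\kappa)$ embeds in the kernel of
$$\sigma_F:H^n(Y^\circ,L^{-j-1})\to H^n(Y^\circ,\mathcal J\otimes L^{-j}).$$
Since $H^n(Y_\kappa,L^{-j-1})=0$, this kernel embeds in the part of $H^{n+1}_{\Sigma_\kappa}(L^{-j-1})$ annihilated by the ideal of $\Sigma_\kappa$. More precisely, it embeds in
$$\ker\bigl(\operatorname{Ext}^{n+1}(\mathcal O_{\Sigma_\kappa},L^{-j-1})\to H^{n+1}(Y_\kappa,L^{-j-1})\bigr).$$
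This map is Serre dual to the surjective restriction map in (H2), so it is injective. This proves (3.3).

Now let $A\to K\to I^1\to I^2\to\cdots$ be the minimal injective resolution of the regular ring $A$. The module $I^c$ is a direct sum of filtered unions of finite length $A_{\mathfrak p}$-modules, for primes $\mathfrak p$ of height $c$. By (3.3), $M\otimes I^c$ has cohomology only in degrees $\ge i+1-c$. Hence $M\otimes(K/A)$ has cohomology only in degrees $\ge i$.

It follows that $H^l(M)\to H^l(M\otimes K)$ is injective for $l\le i$. Together with (3.2) for $\kappa=K$, this proves (b). ∎

*Proof of Theorem 3.1.*

**Step 1: reduction to characteristic $p$.** Let $R$ be the local ring of $B_\Lambda$ at the generic point of its closed fibre. It is an excellent discrete valuation ring, and $W_R$ is smooth over $R$.

After a finite extension of $R$, every component of $\Theta$ has a normal projective model mapping to $W_R\times_RW_R$, with generically smooth closed fibre. This is the reduced fibre theorem [St, Tag 09IL]. By §2, $\Theta$ acts on $H^i(W_R,\Omega^j_{W_R/R})$, compatibly with a negligible correspondence on the geometric closed fibre $W_{\bar K}$.

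By (H1) and Serre duality, $H^1(Y,K_Y\otimes L^{i+1})=0$. So each residue class on the closed fibre lifts to a residue class $\alpha$ over $R$. By assumption, the boundary of $(\Theta_*-\lambda)\alpha$ in $H^{i+1}(Y_R,\mathcal G)$ is torsion. This group is torsion-free by Lemma 3.2(a), so the boundary vanishes.

Thus the hypothesis of the theorem holds for a negligible correspondence on $W_{\bar K}$, which we again call $\Theta$.

**Step 2: extension over the singular members.** Let $P$ be the complex of finite free $A$-modules
$$P^l=H^0(Y,\mathcal K^l)\otimes_kA,\qquad 0\le l\le i,$$
whose differential is the wedge product with the universal jet. There is a map $P\otimes\mathcal O_{\mathcal W}\to\overline{\mathcal K}$. In the derived category of $\mathcal W^\circ$ it gives
$$\rho:P\otimes\mathcal O\to\Omega^j_{\mathcal W^\circ/B}.$$
At $F_0$, the section $\omega$ is a $0$-cocycle of $P\otimes k$, and $\rho(\omega)=\eta$.

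Choose a divisor $D\subset W_{\bar K}$ containing the images $g(T)$ of all components of $\Theta$. By flattening and [dJ], there is a smooth alteration $B'\to B$ with two properties. The components of $\Theta$ are defined over $k(B')$. The divisor $D$ extends to a closed subscheme $\mathcal D\subset\mathcal W_{B'}$ with fibres of dimension at most $n-1$.

We shall construct a morphism
$$\theta:P\otimes\mathcal O\to\Omega^j_{\mathcal W^\circ_{B'}/B'}\tag{3.4}$$
in the derived category of $\mathcal W^\circ_{B'}$. It will vanish off $\mathcal D$ and induce $\Theta_*\circ\rho$ on the cohomology of the generic fibre.

It suffices to treat one component $T$. Choose an integral model $\mathcal T$ with $B$-morphisms $f:\mathcal T\to\mathcal W$ and $g:\mathcal T\to\mathcal W^\circ_{B'}$, where $g$ is proper with image in $\mathcal D$. After a blow-up, the ideal of $\Sigma$ pulls back under $f$ to an invertible ideal $\mathcal O(-E)$. The generic fibre is unchanged.

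We first show that
$$\operatorname{im}\bigl(f^*\Omega^j_Y\to\Omega^j_{\mathcal T/B'}\bigr)\subset\mathcal O(-(i+1)E)\cdot\Omega^j_{\mathcal T/B'}.\tag{3.5}$$
Near a point of $\Sigma$, the tangent space bound gives a basis of $\Omega^1_Y$ in which all but at most $j-i-2$ elements have the form $dy$, with $y$ in the ideal of $\Sigma$. A wedge of $j$ basis elements therefore contains at least $i+2$ such factors.

If $\tau$ is a local equation of $E$, then $f^*y=\tau y'$ and $f^*dy=\tau\,dy'+y'\,d\tau$. A wedge of $i+2$ such forms is divisible by $\tau^{i+1}$. This proves (3.5).

Now $dF$ is a nowhere vanishing section of $f^*(\Omega^1_Y\otimes L)(-E)$. The complex
$$\widetilde{\mathcal K}^l=(f^*\overline{\mathcal K}^l)((i-l)E),\qquad 0\le l\le i,$$
with differential $dF\wedge$, contains $f^*\overline{\mathcal K}$ and is exact in positive degrees. Its kernel $\mathcal N$ in degree $0$ consists locally of the sections $dF\wedge\beta$ with $\beta\in f^*\Omega^j_Y((i+1)E)$.

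The relative differential of $F$ vanishes on $\mathcal T$. So by (3.5), the rule $dF\wedge\beta\mapsto\beta|_{\mathcal T}$ is a well-defined map $\mathcal N\to\Omega^j_{\mathcal T/B'}/\text{torsion}$. We obtain
$$P\otimes\mathcal O_{\mathcal T}\to f^*\overline{\mathcal K}\to\widetilde{\mathcal K}\simeq\mathcal N\to\Omega^j_{\mathcal T/B'}/\text{torsion}.$$
Adjunction and the trace (2.1) give (3.4). It vanishes off $\mathcal D$ because it factors through a complex supported on $g(\mathcal T)$. On the generic fibre $E$ is empty, so it induces $T_*\circ\rho$.

**Step 3: comparison of $\theta$ and $\lambda\rho$.** Let $A^+$ be the integral closure of $A$ in $\bar K$. We use two theorems about rings of characteristic $p$.

* Since $A$ is an excellent regular domain, $A^+$ is flat over $A$ (Hochster–Huneke [HH]).
* For every proper $A$-scheme, the higher cohomology of the structure sheaf is killed by pullback to a finite surjective cover (Bhatt [Bh, Theorem 1.5]).

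Let $B''$ range over the alterations of $B'$ with function field embedded in $\bar K$. By the second theorem, $\varinjlim H^q(B'',\mathcal O)$ is $A^+$ for $q=0$ and vanishes for $q>0$.

Compose $\theta-\lambda\rho$ with the boundary map of (3.1). By the Künneth formula, the result is an element
$$\epsilon\in\operatorname{Hom}_{D(A)}\bigl(P,\,M\otimes^L_AR\Gamma(B',\mathcal O)\bigr).$$
Since $P$ is perfect, the colimit of these groups over all $B''$ is $\operatorname{Hom}_{D(A)}(P,M\otimes A^+)$.

The complex $P$ lies in degrees $\le i$. By Lemma 3.2 and flatness, $M\otimes A^+$ has cohomology only in degrees $\ge i$, and $H^i(M)\otimes A^+$ embeds in $H^i(M)\otimes\bar K$. Hence
$$\operatorname{Hom}_{D(A)}(P,M\otimes A^+)=\operatorname{Hom}_A\bigl(H^i(P),H^i(M)\otimes A^+\bigr)\hookrightarrow\operatorname{Hom}_A\bigl(P^i,H^i(M)\otimes\bar K\bigr).$$
By Step 1, the image of $\epsilon$ in the last group is zero. So $\epsilon$ vanishes on some $B''$. Over this $B''$, the morphism $\theta-\lambda\rho$ lifts to a morphism $P\otimes\mathcal O\to\Omega^j_Y$ on $\mathcal Y^\circ_{B''}$.

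**Step 4: evaluation at $W_0$.** Restrict to a $k$-point of $B''$ above $F_0$ and apply these morphisms to the cocycle $\omega$. We find that $\theta(\omega)-\lambda\eta$ is the restriction of a $j$-form on $Y\setminus\operatorname{Sing}W_0$. The singular locus has codimension at least two in $Y$, so this form extends to $Y$. It is zero by (H1).

Thus $\theta(\omega)=\lambda\eta$ on $W_0^\circ$. But $\theta(\omega)$ vanishes on the dense open complement of $\mathcal D$, and $\eta\ne0$. Hence $\lambda=0$ in $k$. ∎

## 4. The degeneration and Theorem B

### 4.1. The family

Fix an integer $e\ge2$ with $ep<d$. Let $q_1,\dots,q_m$ be forms of degree $e$ defining a smooth complete intersection $Z\subset\mathbb P^N$ of dimension $\delta=N-m$.

Let $\mathbf P\to\mathbb P^N$ be the $\mathbb P^m$-bundle with coordinates of bidegrees
$$\deg x_\mu=(1,0),\qquad\deg u_0=(0,1),\qquad\deg u_1=\dots=\deg u_m=(e,1).$$
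Let $\pi:Y\to Z$ be its restriction to $Z$, so that $\dim Y=n+1$. Put $L=\mathcal O(d,p)$, and let $B$ be the space of forms
$$F=\sum_{|I|=p}a_I(x)u^I,\qquad\deg a_I=d-e(I_1+\dots+I_m)\ge1.$$
This is a very ample linear system. Put $W=\{F=0\}\subset Y$ and $S=W\cap\{u_0=0\}$.

In the chart $u_0=1$ of $\mathbf P\times\mathbb A^1_t$, define
$$\mathcal U=\{F=0,\ q_1=tu_1,\ \dots,\ q_m=tu_m\}.\tag{4.1}$$
The fibre at $t=0$ is $U=W\setminus S$. The fibre at $t\ne0$ is the degree $d$ hypersurface
$$X_t=\{F(x;t,q_1,\dots,q_m)=0\}\subset\mathbb P^N.$$

Suppose that the coefficients of the form multiplying $u_0^p$ are algebraically independent over all the other data. Then the geometric generic fibre has algebraically independent coefficients. It is therefore identified with $X$ by a field isomorphism $\overline{\mathbb C(t)}\cong\mathbb C$. The assertions of Theorems B and C are invariant under field isomorphisms; for Theorem B, use $\ell$-adic cohomology.

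**Lemma 4.1.** *Work over $\mathbb C$, with $W$ and $S$ smooth. Suppose that the geometric generic fibre of (4.1) is smooth and has a negligible cycle acting by $\lambda$ on primitive cohomology. Then $W$ has a negligible cycle $\Theta_0$ such that $\Theta_{0*}-\lambda$ maps the Gysin kernel $H^n(W,\mathbb Q)_{\rm van}$ into the image of $H^n(Y,\mathbb Q)$.*

*Proof.* The cycle is defined over a smooth curve $C$ finite over $\mathbb A^1$. Choose a point $0\in C$ above $t=0$. Take the closure of the cycle in $\mathcal U_C\times_C\mathcal U_C$, restrict it to $U\times U$, and let $\Theta_0$ be its closure in $W\times W$. It is negligible, because the closure of a divisor in the generic fibre meets $U$ in a divisor.

The divisor $S$ is ample in $\{u_0=0\}=Z\times\mathbb P^{m-1}$. By the Lefschetz theorem, $H^{n-2}(S)$ comes from $Y$. So the image of $H^{n-2}(S)\to H^n(W)$, which is the kernel of restriction to $U$, consists of classes from $Y$. A vanishing class $v$ is orthogonal to such classes, so $v|_S=0$.

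Let $U_1\subset W$ be the complement of a closed tubular neighbourhood of $S$. Lift $v$ to $\tilde v\in H^n_c(U_1)$. The family is smooth along $U$, and $U_1$ is relatively compact in $U$. So there is a continuous family of open embeddings $\iota_c$ of $U_1$ into the fibres over points $c\in C$ near $0$.

For $c\ne0$, the class $\iota_{c!}\tilde v$ is primitive, since its pairing with a power of the hyperplane class equals that of $v$. Hence
$$\iota_c^*\Theta_{c*}\iota_{c!}\tilde v=\lambda v|_{U_1}.$$
The left side depends only on the pullback of $[\Theta_c]$ to $U_1\times U_1$, which is independent of $c$, including at $c=0$. Thus $\Theta_{0*}v-\lambda v$ vanishes on $U_1$, hence on $U$. It therefore comes from $Y$. ∎

### 4.2. Verification of the hypotheses

Assume $4p+1\le d\le N$. Take
$$e=4,\qquad m=\Bigl\lceil\frac{N+1-d}{4}\Bigr\rceil,\qquad i=m,\qquad j=\delta-1.$$
Then $m\ge1$ and $i+j=n$. Since $4m\le N+4-d\le N-5$, we have
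$$4m+d-N-1\ge0,\qquad\delta\ge3m+5.\tag{4.2}$$

**Proposition 4.2.** *For general $q_1,\dots,q_m$ over $k$, the data $(Y,L,B)$ satisfy (H1)–(H3).*

*Proof.* **(H1).** In every characteristic, a smooth complete intersection satisfies
$$H^b(Z,\Omega^a_Z(s))=0\quad(a+b>\delta,\ s>0),\qquad H^0(Z,\Omega^a_Z)=0\quad(0<a<\delta);$$
see [De]. In particular $H^0(Y,\Omega^j_Y)=H^0(Z,\Omega_Z^{\delta-1})=0$.

Filter $\Omega^a_Y$ with quotients $\pi^*\Omega_Z^{a-r}\otimes\Omega^r_{Y/Z}$, where $r\le m$. For $c>0$, Bott vanishing shows that $\Omega^r_{Y/Z}\otimes L^c$ has no higher direct images. Decomposing its direct image by multidegree in the $u_\nu$ expresses it as a sum of line bundles $\mathcal O_Z(s)$ with $s\ge c(d-4p)>0$.

Hence $H^b(Y,\Omega^a_Y\otimes L^c)=0$ for $a+b>\delta+m$. Serre duality gives (H1).

**(H2).** Fix $y\in Y$ with $u_0(y)\ne0$, and put $z=\pi(y)$. A change of coordinates $u_\nu\mapsto u_\nu+h_\nu(x)u_0$ lets us assume that $u_1=\dots=u_m=0$ at $y$.

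The system $B$ generates $2$-jets at $y$, because $p\ge2$ and $d\ge8$. So a general member singular at $y$ has quadratic part defining a smooth quadric. Its singular scheme at $y$ has length $1$, except when $p=2$ and $\dim Y$ is odd, in which case it has length $2$.

We check that such a member has no other singular point $y'$.

* Suppose $\pi(y')\ne z$ and $u_0(y')\ne0$. Choose a linear form $\ell(x)$ vanishing at $z$ but not at $\pi(y')$. The members divisible by $\ell^2$ are singular at $y$ and generate the $1$-jets at $y'$. So singularity at $y'$ imposes $n+2$ further conditions, while $y'$ has $n+1$ parameters.
* The remaining points $y'\ne y$ form a set of dimension at most $n$. At each of them, one of $u_1,\dots,u_m$ is nonzero. The members not involving $u_0$ are singular at $y$. They are pulled back from a very ample system on the $n$-fold $Z\times\mathbb P^{m-1}$ by a map that is smooth at $y'$. So singularity at $y'$ imposes at least $n+1$ further conditions.

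Finally, $K_Y\otimes L^{j+1}=\mathcal O(\delta d-N-1,\ \delta p-m-1)$. By (4.2), the first entry is at least $4$ and the second at least $1$. So its sections generate $1$-jets on $\{u_0\ne0\}$. This proves (H2).

**(H3).** Take
$$F_0=a_0u_0^p+\dots+a_mu_m^p,$$
with the $a_\nu$ and $q_\nu$ general. Locally on $\mathbf P$, write $f_u$ for $F_0$ viewed as a function of $x$ with $u$ fixed.

At a fixed point $(z,u)\in\mathbf P$, the $1$-jet of $f_u$ and the $2$-jets of the $q_\nu$ can be prescribed independently. Since $\dim\mathbf P=N+m$, a condition of codimension $N+m+1$ on these jets holds nowhere for a general choice. We apply this twice.

First, the conditions that $z\in Z$ and that the $1$-jet of $f_u$ on $\mathbb P^N$ vanish at $z$ have codimension $m+N+1$. So at every singular point of $W_0$ we have $df_u=\sum c_\nu dq_\nu$ at $z$, with some $c_\nu\ne0$.

Second, at such a point the quadratic part of $f_u|_Z$ is that of $f_u-\sum c_\nu q_\nu$ on $T_zZ$. It is arbitrary as the quadratic parts of the $q_\nu$ vary. Its Hessian is thus an arbitrary symmetric matrix, or an arbitrary alternating matrix if $p=2$. In either case, corank at least $m+1$ has codimension at least $m(m+1)/2\ge m$. Together with the $m+(\delta+1)$ conditions for a singular point, this gives codimension at least $N+m+1$.

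So the Hessian in the directions of $Z$ has rank at least $\delta-m$ at every singular point. The tangent spaces of $\operatorname{Sing}W_0$ consequently have dimension at most
$$(\delta+m)-(\delta-m)=2m\le\delta-m-3=j-i-2.$$

It remains to construct $\omega$. A local frame $s$ of $L$ determines a lift $\varepsilon_s\in\mathcal J$ of $1$, such that the jet of $hs$ is $(h\varepsilon_s+dh)\otimes s$. For a unit $w$ we have $\varepsilon_{ws}=\varepsilon_s+dw/w$.

Use frames of the form $x_\mu^r u_\nu^p$. In characteristic $p$, the logarithmic differentials of their transition functions lie in $\pi^*\Omega^1_Z$. So the $\varepsilon_s$ and $\pi^*\Omega^1_Z$ span a subbundle $\mathcal J'\subset\mathcal J$ of rank $\delta+1=j+2$, with determinant $\pi^*K_Z$.

Since $F_0$ involves only $p$-th powers of the $u_\nu$, its jet lies in $\mathcal J'\otimes L$. Therefore $\sigma_{F_0}\wedge$ kills every section of $\det\mathcal J'\otimes L$. By (4.2) we may take
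$$\omega=x_0^{\,4m+d-N-1}u_0^p\in H^0(Y,\pi^*K_Z\otimes L).$$
Its image in $\Omega^{\delta}_Y\otimes L$ is nonzero wherever $x_0u_0\ne0$. This open set meets $W_0$, and the smooth locus of $W_0$ is dense. ∎

### 4.3. Proof of Theorem B

If $d\ge n+2$, then $X$ has a nonzero holomorphic $n$-form. A negligible cycle kills it, so $\lambda=0$.

Otherwise, lift the $q_\nu$ of Proposition 4.2 to $\Lambda$, and let $F$ be the generic point of $B_\Lambda$. Identify the algebraic closure of the function field of $B_\Lambda$ with $\mathbb C$. Then $W$ and $S$ are smooth, and the geometric generic fibre of (4.1) is identified with $X$.

Lemma 4.1 gives a negligible cycle $\Theta_0$ on $W$. Residue classes are vanishing classes, so by the Hodge decomposition $\Theta_0$ satisfies the hypothesis of Theorem 3.1. Hence $p\mid\lambda$.

A cohomological decomposition of the diagonal is an equality $[\Delta_X]=[x\times X]+[\Theta]$ with $\Theta$ negligible. It would give $\lambda=1$, which is impossible for $d\ge9$ by taking $p=2$. ∎

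## 5. Proof of Theorem A

There are cycles $\Gamma\in CH_n(X\times X')$ and $\Gamma'\in CH_{\dim X'}(X'\times X)$, a prime $p\le(d-1)/4$, and an integer $\lambda$ prime to $p$, such that $\lambda\Delta_X-\Gamma'\circ\Gamma$ is represented by a cycle supported on $D\times X$ with $D\subsetneq X$.

For a generically finite map of degree $\lambda$, take $\Gamma'$ to be its graph and $\Gamma$ the transpose. For a stable birational equivalence, take $\lambda=1$ and $p=2$. Here we use that birational maps and projections $V\times\mathbb P^r\to V$ are isomorphisms in the category of birational correspondences [KS].

The transpose of $\lambda\Delta_X-\Gamma'\circ\Gamma$ is negligible and acts on $H^n(X)$ as $\lambda-\Gamma^*\Gamma'^*$. By Theorem B, the morphism of Hodge structures
$$\Gamma'^*:H^n(X,\mathbb Q)_{\rm prim}\to H^n(X',\mathbb Q)$$
is nonzero. Its source is simple, because $X$ is very general and the monodromy is Zariski dense in the orthogonal or symplectic group [Be]. So the morphism is injective, which proves (1).

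Suppose that $X'$ is a smooth hypersurface of degree $d'\le d$. Outside the middle degree its cohomology groups have rank at most one, so $\dim X'=n$. The primitive Betti number is strictly increasing in the degree. Hence $d'=d$ and
$$H^n(X,\mathbb Q)_{\rm prim}\cong H^n(X',\mathbb Q)_{\rm prim}.$$

The generic Torelli theorem says that, for very general $X$, such an isomorphism of rational Hodge structures implies $X\cong X'$. For $d\ge9$ and $d\nmid n+2$ this is Donagi's theorem [Do], in the form stated in [V22]. For $d\mid n+2$ and $d\ge d_0$ it is the main theorem of [V22]. ∎

## 6. Rulings and endomorphisms

This section takes place in characteristic $0$. We use Matsusaka's theorem [K96, IV.1.6]: if the generic fibre of a normal model over a discrete valuation ring is ruled, then so is every component of its closed fibre.

### 6.1. Proof of Theorem C(1)

Use §4.1 with $e=p=2$ and $m=\lceil(N+1)/2\rceil$. Then $K_Z$ is effective, so $Z$ is not uniruled. Since $N\ge9$, we have $\delta\ge4$ and $5\le m\le\delta+2$.

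Choose coordinates $x_0,s_1,\dots,s_\delta,y_1,\dots,y_m$ on $\mathbb P^N$. Put $q_\nu=x_0y_\nu-\varphi_\nu(s,y)$, where the $\varphi_\nu$ are general quadratic forms. Then $Z$ is smooth. In the chart $x_0=1$, the $s_\mu$ are local parameters on $Z$ at the origin.

Define a valuation $\mathbb C(Z)^*\to\mathbb Z^\delta$ by taking leading monomials. We first minimize the exponent of $s_\delta$, then the total degree, and then break ties lexicographically. By generality, there are linear combinations $y',y''$ of $y_1,y_2,y_3$ with leading monomials $s_1s_2$ and $s_1s_3$.

Let $\ell_1,\dots,\ell_m$ be the first $m$ terms of the list
$$x_0,\ s_1,\ \dots,\ s_{\delta-1},\ y',\ y''.$$
Their values, and that of $s_\delta$, are distinct modulo $2$. So the quadric $Q$ over $\mathbb C(Z)$ defined by $\langle s_\delta,\ell_1,\dots,\ell_m\rangle$ is anisotropic.

Over $\mathbb C(Z)(\sqrt{-s_\delta})$, the quadric $Q$ has a point. The subform $\langle\ell_1,\dots,\ell_m\rangle$ stays anisotropic over this field, by the same valuation argument. By the Lang–Nishimura lemma, the subform stays anisotropic over the function field of $Q$. Hence $Q$ has first Witt index $1$.

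For such a quadric, the theorem of Karpenko and Merkurjev [KM] says the following. If a complete variety $V$ has only closed points of even degree and has a point over the function field of $Q$, then $\dim V\ge\dim Q$.

Thus $Q$ is not ruled over $\mathbb C(Z)$. Indeed, if $Q$ were birational to $V\times\mathbb P^1$ with $V$ smooth and projective, then $V$ would contradict this statement, by Lang–Nishimura and Springer's theorem.

Now take
$$F=x_0^{d-1}s_\delta u_0^2+x_0^{d-5}\sum_{\nu=1}^m\ell_\nu u_\nu^2+t\,G\,u_0^2,$$
where $G$ is a generic form of degree $d$. The geometric generic fibre of (4.1) is $X$. The fibre at $t=0$ has a component $W'$ of multiplicity one whose generic fibre over $Z$ is $Q$.

Since $Z$ is not uniruled, a ruling of $W'$ would be a ruling over $Z$. So $W'$ is not ruled. The family is smooth at the generic point of $W'$, so this component persists after finite base change. By Matsusaka's theorem, $X$ is not ruled. ∎

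### 6.2. Proof of Theorem C(2)

If $X$ is of general type, the assertions are immediate. So assume $3p+1\le d\le N+1$, which gives $N\ge9$.

Use §4.1 with $e=3$ and $m=\lceil(N+2)/3\rceil$. Then $K_Z$ is very ample, $\delta\ge m+1$, and $p<m$. Take $F=\sum_{\nu=0}^m a_\nu u_\nu^p$ with generic $a_\nu$. Let $Q$ be the generic fibre of $W\to Z$. It is a smooth Fano hypersurface of dimension $m-1$.

The group $\operatorname{Aut}Z$ is finite and $\delta\ge m+1$. So by generality there is a point $z\in Z$ such that:

* $a_0,\dots,a_m$ vanish at $z$ and have independent differentials there;
* no $a_\nu$ vanishes at $\gamma(z)$ for any $\gamma\in\operatorname{Aut}Z\setminus\{1\}$.

At the valuation $\operatorname{ord}_z$, the variety $Q$ has good reduction. Its reduction is the generic diagonal hypersurface $Q_0=\{\sum t_\nu u_\nu^p=0\}$, over a purely transcendental extension of $\mathbb C(t_1/t_0,\dots,t_m/t_0)$.

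**Lemma 6.1.** *For every $(m-1)$-cycle on $Q\times Q$ or on $Q_0\times Q_0$, the degrees over the two factors are congruent modulo $p$.*

*Proof.* By specialization it suffices to treat $Q_0$. Purely transcendental extensions do not change Chow groups, so we may work over $\mathbb C(t_0,\dots,t_m)$. Consider
$$\Bigl\{(t,u,u'):\sum t_\nu u_\nu^p=\sum t_\nu u_\nu'^p=0\Bigr\}\subset\mathbb A^{m+1}\times\mathbb P^m\times\mathbb P^m.$$
It is a vector bundle over $\mathbb P^m\times\mathbb P^m$ away from the graphs of the diagonal automorphisms in $\mu_p^{m+1}$.

By localization, $CH_{m-1}(Q_0\times Q_0)$ is therefore generated by these graphs and by monomials in the two hyperplane classes. The graphs have degrees $(1,1)$. The monomials have both degrees divisible by $p$. ∎

In particular, $Q_0$ has no rational point.

**Lemma 6.2.** *Every dominant rational self-map of $W$ has degree $\equiv1\pmod p$. Every generically finite dominant map $V\times\mathbb P^1\dashrightarrow W$ has degree divisible by $p$.*

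*Proof.* The general fibres of $W\to Z$ are rationally connected, and $Z$ is not uniruled. So a dominant self-map of $W$ descends to a dominant self-map $\gamma$ of $Z$. This is an automorphism because $K_Z$ is ample. We obtain a rational map $(\gamma^{-1})^*Q\dashrightarrow Q$.

If $\gamma\ne1$, the source has a point over the completion at $\operatorname{ord}_z$, by Hensel's lemma, and the target does not. This contradicts Lang–Nishimura. So $\gamma=1$, and Lemma 6.1 applies to the graph.

For a map $\psi:V\times\mathbb P^1\dashrightarrow W$, the induced map to $Z$ factors through $V$. Pair $\psi$ with the non-dominant map $(v,s)\mapsto\psi(v,s_0)$, for general $s_0$. This gives a cycle on $Q\times Q$ of degrees $(\deg\psi,0)$. Now apply Lemma 6.1. ∎

Let $\mathcal X$ be the strict transform of $\{t^pa_0+\sum_{\nu\ge1}a_\nu q_\nu^p=0\}$ in the blow-up of $\mathbb P^N\times\mathbb A^1$ along $Z\times0$. It is a general member of a base point free system. By Bertini's theorem it is smooth, and its closed fibre is a reduced normal crossing divisor $W\cup X_1$.

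Here $X_1$ is a smooth, nef and big divisor in the rational variety $\operatorname{Bl}_Z\mathbb P^N$. Since $0<\delta<n$, Kawamata–Viehweg vanishing gives $H^\delta(X_1,\mathcal O)=0$. As $Z$ has a nonzero $\delta$-form, $X_1$ does not dominate $Z$. Hence it does not dominate $W$.

Let $\phi$ be a dominant rational endomorphism of the geometric generic fibre $X$. Define it over a finite extension $K'$ of $\mathbb C(t)$, and choose a place above $t=0$. Let $v_W$ be the valuation of $K'(X)$ defined by $W$. Then
$$\deg\phi=\sum_v e_v\,[\kappa(v):\mathbb C(W)],\tag{6.1}$$
where $v$ runs over the extensions of $v_W$ along $\phi^*$ and $e_v$ is the ramification index.

Each $v$ is divisorial. The base change of $\mathcal X$ is resolved by inserting $\mathbb P^1$-bundles over $W\cap X_1$, and exceptional divisors over a regular scheme are ruled [K96, VI.1.2]. So there are three possibilities.

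* The field $\kappa(v)$ is ruled. Its contribution to (6.1) is divisible by $p$, by Lemma 6.2.
* The valuation $v$ is that of $X_1$. This is impossible, since $X_1$ does not dominate $W$.
* The valuation $v$ is $v_W$. Then $e_v=1$, and its contribution is $1$ modulo $p$, by Lemma 6.2.

Thus $\deg\phi\equiv0$ or $1\pmod p$.

For a map $V\times\mathbb P^1\dashrightarrow X$, formula (6.1) holds in the same way. Now every $\kappa(v)$ is ruled, by Matsusaka's theorem. So the degree is divisible by $p$. ∎

## References

* [BBPZ] C. Böhning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, *Stable irrationality of quartic hypersurfaces*, arXiv:2611.15702.
* [Be] A. Beauville, *Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections complètes*, Lecture Notes in Math. 1194 (1986).
* [Bh] B. Bhatt, *Derived splinters in positive characteristic*, Compos. Math. 148 (2012).
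* [CS] N. Chen, D. Stapleton, *Rational endomorphisms of Fano hypersurfaces*, arXiv:2103.12207.
* [De] P. Deligne, *Cohomologie des intersections complètes*, SGA 7 II, Exposé XI.
* [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
* [Do] R. Donagi, *Generic Torelli for projective hypersurfaces*, Compos. Math. 50 (1983).
* [Fi] E. Fiammengo, *Hypersurfaces that are far from ruled*, arXiv:2611.22972.
* [HH] M. Hochster, C. Huneke, *Infinite integral extensions and big Cohen–Macaulay algebras*, Ann. of Math. 135 (1992).
* [Ho] J. Hotchkiss, *The rationality problem for hypersurfaces of degree at least five*, arXiv:2610.10509.
* [K95] J. Kollár, *Nonrational hypersurfaces*, J. Amer. Math. Soc. 8 (1995).
* [K96] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.
* [K04] J. Kollár, *Specialization of zero cycles*, Publ. RIMS 40 (2004).
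* [K19] J. Kollár, *The rigidity theorem of Fano–Segre–Iskovskikh–Manin–Pukhlikov–Corti–Cheltsov–de Fernex–Ein–Mustaţă–Zhuang*, in *Birational Geometry of Hypersurfaces*, Springer, 2019.
* [KM] N. Karpenko, A. Merkurjev, *Essential dimension of quadrics*, Invent. Math. 153 (2003).
* [KS] B. Kahn, R. Sujatha, *Birational motives, I: pure birational motives*, Ann. K-Theory 1 (2016).
* [Li] J. Lipman, *Dualizing sheaves, differentials and residues on algebraic varieties*, Astérisque 117 (1984).
* [Mo] S. Mori, *On a generalization of complete intersections*, J. Math. Kyoto Univ. 15 (1975).
* [Pu] A. Pukhlikov, *Birational geometry of Fano hypersurfaces of index two*, Math. Ann. 366 (2016).
* [Sh] E. Shinder, *Variation of stable birational types of hypersurfaces*, with an appendix by C. Voisin, arXiv:1903.02111.
* [St] *The Stacks Project*.
* [To] B. Totaro, *Hypersurfaces that are not stably rational*, J. Amer. Math. Soc. 29 (2016).
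* [V22] C. Voisin, *Schiffer variations and the generic Torelli theorem for hypersurfaces*, Compos. Math. 158 (2022), arXiv:2004.09310.
* [V26] C. Voisin, *On the stable birational type of Fano threefolds*, arXiv:2611.14417.
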